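\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbb T}
\newcommand{\bK}{\mathbb K}
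\newcommand{\bM}{\mathbb M}
\newcommand{\one}{\mathbf1}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\la}{\lessapprox}
\allowdisplaybreaks[1]

\title{The Compactness Threshold $\gamma=9/8$ and Finite-Energy Weak Solutions for the 3D Compressible Navier--Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that $\gamma=9/8$ is the exact threshold for sequential stability
of finite-energy renormalized weak solutions to the 3D compressible
Navier--Stokes equations. For $1\le\gamma<9/8$, which includes the
isothermal law, we construct global solutions with the energy equality for
a set of large data that is dense in $L^\gamma\times L^1$. Each of these
data has infinitely many solutions, and a sequence of them converges
strongly to a pair that is not a solution. For $\gamma>9/8$ in 3D and
$\gamma\ge1$ in 2D, we prove sequential stability and global existence for
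all finite-energy data. The results hold in every bounded open set, with
the no-slip condition.
\end{abstract}

\section{Introduction}\label{sec:intro}

A central question for viscous compressible fluids is whether the
finite-energy theory in three dimensions extends to all adiabatic exponents
$\gamma\ge1$. We study this question for the system
\begin{align}
 \partial_t\rho+\dv(\rho u)&=0,\label{eq:mass}\\
 \partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla\rho^\gamma&=\dv\bS(u),
 \label{eq:mom}
\end{align}
where $\bS(u)=\mu(\nabla u+\nabla u^{\mathsf T})+\lambda\dv u\,\Id$. The
fluid fills a bounded open set $\Omega\subset\R^d$, $d\in\{2,3\}$, whose
boundary may be arbitrary. The viscosities are constant, and
\[
 u|_{\partial\Omega}=0,\qquad \mu>0,\qquad 2\mu+d\lambda\ge0 .
\]
The internal energy is $P(r)=r^\gamma/(\gamma-1)$ if $\gamma>1$, and
$P(r)=r\log r-r+1$ if $\gamma=1$. We write $m=\rho u$ and
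$Q_T=(0,T)\times\Omega$. Initial data $(\rho_0,m_0)$ have finite energy if
\begin{equation}\label{eq:data}
 \rho_0\ge0,\qquad
 E_0:=\int_\Omega\Big(\frac{|m_0|^2}{2\rho_0}+P(\rho_0)\Big)dx<\infty .
\end{equation}
On $\{\rho_0=0\}$ we require $m_0=0$ and read the quotient as zero.

In 3D, global solutions for all such data were constructed by Lions
\cite{Lions} for $\gamma\ge9/5$ and by Feireisl, Novotn\'y and Petzeltov\'a
\cite{FNP} for $\gamma>3/2$. In 2D this theory covers $\gamma>1$. The 2D
isothermal case was treated by Plotnikov and Weigant \cite{PW} at the level
of distributional solutions. Yu \cite{Yu} then proved sequential stability
and existence of renormalized solutions for all data \eqref{eq:data} in
bounded planar $C^2$ domains.

The 3D range has recently been enlarged twice. Starting from Serre's
compensated integrability \cite{Serre}, Hong, Peng and Zhu \cite{HPZ}
reached $\gamma>4/3$ on the torus, and they state the same range for smooth
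bounded domains. Liu and Zhang \cite{LZ} reached $\gamma>9/8$ on $\R^3$
through a bound for the momentum in $L^2_tH^{-s}_x$ with $s<1$. These
results come from compactness arguments, and one may hope that better
estimates would carry them to $\gamma=1$.

Our main result is that this is impossible: sequential stability fails for
every $\gamma\in[1,9/8)$. The mechanism behind this failure also produces
solutions. It gives global finite-energy solutions of the 3D isothermal
system for a dense set of large data. We use the solution concept of
\cite{Yu}.

\begin{definition}[Finite-energy renormalized weak solution]\label{def:sol}
A pair $(\rho,u)$ with $\rho\ge0$ is a global \emph{renormalized weak
solution} with data $(\rho_0,m_0)$ if the following hold for all $T>0$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $P(\rho),\rho|u|^2\in L^\infty(0,T;L^1(\Omega))$ and
$u\in L^2(0,T;H^1_0(\Omega))$. The pair $(\rho,m)$ is weakly continuous in
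$L^1(\Omega)$, with value $(\rho_0,m_0)$ at $t=0$.
\item With their initial terms, \eqref{eq:mass} holds weakly in
$[0,T)\times\R^d$ after extension by zero, and \eqref{eq:mom} holds weakly
in $[0,T)\times\Omega$.
\item If $b\in C^1([0,\infty))$ and $b'$ has compact support, then
\begin{equation}\label{eq:ren}
 \partial_tb(\rho)+\dv(b(\rho)u)+(\rho b'(\rho)-b(\rho))\dv u=0
\end{equation}
weakly in $[0,T)\times\R^d$, with initial value $b(\rho_0)$.
\end{enumerate}
It is a \emph{finite-energy} renormalized weak solution if, in addition,
for almost every $t>0$,
\begin{equation}\label{eq:energy}
 \mathcal E(t):=\int_\Omega\Big(\frac12\rho|u|^2+P(\rho)\Big)(t)\,dx
 +\int_0^t\!\!\int_\Omega\bS(u):\nabla u\le E_0 .
\end{equation}
\end{definition}

Smooth momentum tests that only vanish on $\partial\Omega$ are then
admissible as well, by the distance cutoff in \cite[Section~7]{Yu}.

We first state the results above the threshold, in the range
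\begin{equation}\label{eq:range}
 d=2,\ \gamma\ge1,\qquad\text{or}\qquad d=3,\ \gamma>9/8 .
\end{equation}
Put $\beta=\gamma+5$. For the pressure $\rho^\gamma+\delta\rho^\beta$,
Definition~\ref{def:sol} is read with $P(\rho)+\delta\rho^\beta/(\beta-1)$
in place of $P(\rho)$.

\begin{maintheorem}[Sequential stability]\label{thm:A}
Assume \eqref{eq:range}. Let $0\le\delta_n\to0$, and let the open sets
$\Omega_n$ increase to $\Omega$; the choice $\delta_n=0$, $\Omega_n=\Omega$
is allowed. Let $(\rho_n,u_n)$ be finite-energy renormalized weak solutions
in $\Omega_n$ with pressure $p_n=\rho_n^\gamma+\delta_n\rho_n^\beta$.
Suppose that their data converge in $L^1$ to data satisfying
\eqref{eq:data}, and that their initial energies converge to $E_0$. Then,
along a subsequence and for every $T$,
\[
 \rho_n\to\rho\ \text{ in }L^1(Q_T),\qquad
 u_n\rightharpoonup u\ \text{ in }L^2(0,T;H^1_0(\Omega)),
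\]
and $(\rho,u)$ is a finite-energy renormalized weak solution of
\eqref{eq:mass}--\eqref{eq:mom}.
\end{maintheorem}

\begin{maintheorem}[Global existence for all data]\label{thm:B}
Assume \eqref{eq:range}. All data satisfying \eqref{eq:data} admit a global
finite-energy renormalized weak solution.
\end{maintheorem}

These theorems remove the boundary regularity from \cite{Yu} and lower the
3D exponent for the no-slip problem from $4/3$ to $9/8$. The value $9/8$,
and the 3D exponent in Proposition~\ref{prop:mom}, were found first by Liu
and Zhang \cite{LZ} on $\R^3$. Our proof of the momentum bound is local and
applies to arbitrary weak solutions. The next theorem is the main result.

\begin{maintheorem}[Existence and instability below $9/8$]\label{thm:C}
Let $d=3$ and $1\le\gamma<9/8$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item Let $\rho_0$ be smooth and positive near $\overline\Omega$, and let
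$m_0\in C_c^\infty(\Omega;\R^3)$. For every sufficiently large $M$ there is
a global renormalized weak solution with these data and with
$\mathcal E(t)=M$ for almost every $t>0$.
\item There is a set of data, dense for the $L^\gamma\times L^1$ norm among
all data \eqref{eq:data}, with the following property. Each of its elements
admits infinitely many global finite-energy renormalized weak solutions
with $\mathcal E(t)=E_0$ for almost every $t$. A sequence of these
solutions converges in $L^\infty(0,\infty;L^{6/5}\times H^1_0)$ to a pair
$(\rho,u)$ that does not satisfy \eqref{eq:mom}.
\end{enumerate}
All these solutions belong to $C([0,\infty);L^{6/5}\times H^1_0)$ and have
density bounded away from zero.
\end{maintheorem}

By (b), Theorem~\ref{thm:A} is false in 3D for every $\gamma\in[1,9/8)$,
even for exact solutions with fixed data. Two questions remain open. We do
not decide the case $\gamma=9/8$. For $\gamma<9/8$, we do not obtain
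\eqref{eq:energy} for \emph{every} datum: in (a) the energy jumps at $t=0$,
and in (b) the approximating data need not have nearly the same kinetic
energy as the given ones.

The threshold can be read off from one droplet. Give it speed $K\gg1$, mass
$K^{-2}$, and a radius slightly below $K^{-2}$. Its kinetic energy is of
order one, while its viscous dissipation is small. To keep it from
expanding, one must apply a force of order
\[
 (\text{pressure})\times(\text{radius})^2\approx K^{4(\gamma-1)} .
\]
A nonnegative stress of unit integral, spread over a cube of side $\ell$,
can supply a force of order $\ell^{-1}$. We concentrate a given stress so
that it occupies one such cube at a time, for a duration of about $\ell^3$.
Crossing the cube in that time requires $K\approx\ell^{-2}$. The available
force is thus $K^{1/2}$, and this suffices exactly when $\gamma<9/8$.

Concentrating a stress in this way requires momentum to be stored for short
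times. The surrounding fluid cannot store it without too much dissipation.
We store it in heavier and slower droplets, placed at every intermediate
scale in the gaps of a Cantor-type set.

The iteration on subsolutions, and the passage from (a) to (b), follow De
Lellis and Sz\'ekelyhidi \cite{DS}; statement (a) is an analogue of
Wiedemann's theorem for the Euler equations \cite{W}. Spatial
concentration, moving concentrated blocks and concentration in time have
been used in convex integration for other equations; see \cite{BV},
\cite{MS,BCK} and \cite{CL}, respectively. Non-uniqueness for the
compressible system from a state of rest, in a class with bounded density
and square-integrable momentum, is studied in \cite{Rest}. In our setting
the velocity must stay in the energy space, and every error must be turned
into a \emph{nonnegative} stress.

Section~\ref{sec:approx} records the approximation and the energy bounds.
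Section~\ref{sec:weights} proves the momentum bound, and
Section~\ref{sec:flux} deduces strong convergence of the density.
Sections~\ref{sec:sub} and~\ref{sec:drop}, which can be read independently
of the preceding three, contain the construction below the threshold. The
main theorems are proved in Section~\ref{sec:proofs}.

\section{Approximation and uniform estimates}\label{sec:approx}

We use the classical existence theorem for increasing pressures of high
growth; see \cite[Theorem~7.2 and Section~7.5]{Lions} and \cite{FNP,F}.

\begin{proposition}[Fixed artificial pressure]\label{prop:fixed}
Let $\delta>0$ and $\gamma\ge1$. In a smooth bounded domain, all data with
$0\le\rho_0\in L^\beta$ and $|m_0|^2/\rho_0\in L^1$ admit a global
finite-energy renormalized weak solution for the pressure
$\rho^\gamma+\delta\rho^\beta$.
\end{proposition}

Until the end of Section~\ref{sec:flux}, $(\rho_n,u_n)$ is a sequence as in
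Theorem~\ref{thm:A}, extended by zero. For $v\in H^1_0$ we have
$\int\bS(v):\nabla v\ge\mu\|\nabla v\|_2^2$. Hence
\begin{equation}\label{eq:unif}
 \operatorname*{ess\,sup}_{t>0}\int_\Omega
 \big(\rho_n+P(\rho_n)+p_n+\rho_n|u_n|^2\big)
 +\int_0^\infty\!\!\int_\Omega|\nabla u_n|^2\le C .
\end{equation}
Since $P$ is superlinear, $\rho_n$ is uniformly integrable in space,
uniformly in time. By the Cauchy--Schwarz inequality, so is $m_n$.

\section{Convex weights and the momentum bound}\label{sec:weights}

As in \cite{Serre,HPZ}, we test the equations with convex potentials from
optimal transport. Their Hessians need not be square integrable, which is a
problem for the viscous term. We therefore build the weight in finitely
many steps, changing it only where this is needed.

\subsection{A regularized transport potential}

Let $B$ be the closed unit ball of $\R^d$. The next lemma uses the entropic
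regularization of optimal transport. The slow variation of the Hessian is
the self-concordance property exploited in \cite{BE}.

\begin{lemma}\label{lem:pot}
There are $c_0\in(0,1/4]$ and $C$, depending only on $d$, with the
following property. For every probability measure $\vartheta$ on $B$ and
every $\eta\in(0,1]$, there is a smooth convex $\theta$ with $\theta(0)=0$,
$|\nabla\theta|\le1$ and $G:=\Id+D^2\theta\le2\eta^{-1}\Id$, such that the
ellipsoids $E_z=\{z':(z'-z)\cdot G(z)(z'-z)\le c_0\eta\}$ satisfy
\begin{equation}\label{eq:pot}
 \tfrac12G(z)\le G\le2G(z)\ \text{ on }E_z,\qquad
 \vartheta(E_z)\le C\eta^{d/2}(\det G(z))^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
For a convex $1$-Lipschitz function $\psi$ on $B$ with $\psi(0)=0$, put
\[
 \theta(z)=\eta\log\int_Be^{(z\cdot y-\psi(y))/\eta}dy,\qquad
 \tilde\psi(y)=\eta\log\int e^{(z\cdot y-\theta(z))/\eta}d\vartheta(z).
\]
The map $\psi\mapsto\tilde\psi-\tilde\psi(0)$ is a continuous self-map of a
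compact convex subset of $C(B)$. Let $\psi$ be a Schauder fixed point. The
log-concave probability densities
$\pi_z(y)=e^{(z\cdot y-\psi(y)-\theta(z))/\eta}$ on $B$ then satisfy
\begin{equation}\label{eq:marg}
 \int\pi_z(y)\,d\vartheta(z)=|B|^{-1}.
\end{equation}
The mean of $\pi_z$ is $\nabla\theta(z)$, its covariance is
$\eta D^2\theta(z)$, and its third central moment is $\eta^2D^3\theta(z)$.
This gives the bounds on $\nabla\theta$ and $G$. For a log-concave measure,
the $L^4$ and $L^2$ norms of linear functions are comparable \cite{Borell}.
Hence
\[
 |\partial_v\partial_\xi^2\theta|
 \le C\eta^{-1/2}(\partial_v^2\theta)^{1/2}\,\partial_\xi^2\theta .
\]
Let $z'\in E_z$ and $v=z'-z$. Taking $\xi=v$ shows that
$\partial_v^2\theta\le4c_0\eta$ on $[z,z']$ if $c_0$ is small. Then
$\log\partial_\xi^2\theta$ varies by at most $Cc_0^{1/2}$ on this segment,
for every $\xi\ne0$. This proves the first part of \eqref{eq:pot}.

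Put $\bar y=\nabla\theta(z)$. By Chebyshev's inequality, the ellipsoid
\[
 Y=\{y:(y-\bar y)\cdot(\eta D^2\theta(z))^{-1}(y-\bar y)\le2d\}
\]
has $\pi_z$-measure at least $1/2$. For $y\in Y\cap B$,
\[
 \eta\log\frac{\pi_{z'}(y)}{\pi_z(y)}
 =v\cdot(y-\bar y)-[\theta(z')-\theta(z)-v\cdot\bar y]\ge-C\eta .
\]
So $\pi_{z'}(Y)\ge c$ for all $z'\in E_z$, and \eqref{eq:marg} gives
$\vartheta(E_z)\le C|Y|$. This is the second part of \eqref{eq:pot}.
Finally, subtract $\theta(0)$ from $\theta$.
\end{proof}

\subsection{Weights adapted to a measure}

A \emph{cell} is a product $Q=I\times E$ of an interval and an ellipsoid
$E=\{x:(x-x_Q)\cdot H(x-x_Q)\le h\}$, together with the symmetric matrix
$H\ge\Id$. We denote the largest eigenvalue of $H$ by $\Lambda$. Dilations
of sets are always taken about their centers.

\begin{proposition}\label{prop:cells}
Let $U\subset\R\times\R^d$ be open and $\mathcal K\subset U$ compact. Let
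$\bT\in L^1(U)$ and $\Sigma\in L^2(U)$ be symmetric matrix fields with
\[
 \bT\ge\varrho\,\Id\ge0,\qquad
 \partial_t^2\varrho=\dv\dv(\bT-\Sigma)\quad\text{in }U .
\]
Let $f$ be a probability measure on $\mathcal K$, and let
$\varepsilon,\ell\in(0,1)$. Then there are finitely many cells $Q\subset U$
and a Borel partition of $\mathcal K$ into sets $D_Q\subset Q$ such that
\begin{gather}
 \diam E\le\ell,\qquad \Lambda|I|\ge c,\qquad f(D_Q)\le C|E|\det H,
 \label{eq:cells1}\\
 \sum_Q\int_Q\bT:H\le C\ell^{-\varepsilon}
 \big(\|\bT\|_{L^1}+\|\Sigma\|_{L^2}\big).\label{eq:cells2}
\end{gather}
The constants depend only on $\mathcal K$, $U$ and $\varepsilon$.
\end{proposition}

\begin{proof}
Fix an integer $J\ge4/\varepsilon$ and put $\eta=(\ell/2)^{2/J}$. For
$j=0,\dots,J$ we construct cells and a partition with
\begin{gather*}
 h\le\eta^j,\qquad h\Lambda\le1,\qquad c_j\le\Lambda|I|\le1,\qquad
 f(D_Q)\le C_j|E|\det H,\\
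 X_j:=\sum_Q\int_{2Q}\bT:H\le C_j\big(\|\bT\|_1+\eta^{-2}\|\Sigma\|_2\big).
\end{gather*}
The sets $2Q$ will lie in $U$ and overlap at most $C_j$ times. The
constants do not depend on $\eta$, so the case $j=J$ proves the
proposition. For $j=0$, take a fixed cover of $\mathcal K$ by small cells
with $H=\Id$.

\emph{Subdivision.}
Call a cell of generation $j$ \emph{heavy} if
$f(D_Q)>\eta^{d/2}|E|\det H$. Use the variable $z=(H/h)^{1/2}(x-x_Q)$, which
maps $E$ onto $B$. For a heavy cell, apply Lemma~\ref{lem:pot} to the
normalized spatial marginal of $f|_{D_Q}$. For any other cell, take
$\theta=0$ and $G=\Id$. Put $\widehat H=H^{1/2}G(z)H^{1/2}$.

Choose a maximal family of points $z_i\in B$ such that the sets
$\frac18E_{z_i}$ are disjoint. By the slow variation in \eqref{eq:pot}, the
sets $\frac12E_{z_i}$ cover $B$, and the sets $E_{z_i}\subset\frac32B$ have
bounded overlap. In the variable $x$, the set $\frac12E_{z_i}$ is an
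ellipsoid $E'$ with matrix $H'=\widehat H(z_i)\ge H$ and height
$h'=c_0\eta h/4$. Thus $h'\Lambda'\le h\Lambda$, and
\[
 |E'|\det H'=(c_0\eta/4)^{d/2}(\det G(z_i))^{1/2}\,|E|\det H .
\]
For each $i$, cut $I$ into equal intervals $I'$ with
$\Lambda|I|/8\le\Lambda'|I'|\le\Lambda|I|/4$. Distribute $D_Q$ among the
cells $Q'=I'\times E'$. The bound on $f(D_{Q'})$ follows from
\eqref{eq:pot} if $Q$ is heavy, and from $f(D_{Q'})\le f(D_Q)$ otherwise.
The sets $2Q'$ lie in $\frac32Q$ and have bounded overlap, so
\begin{equation}\label{eq:children}
 \sum_{Q'}\int_{2Q'}\bT:H'\le C\int_{\frac32Q}\bT:\widehat H .
\end{equation}

\emph{The cost of a heavy cell.}
Test the equation with $\Phi=h\chi(t)\zeta(z)\theta(z)$, where $\chi\zeta$
is a standard cutoff supported in $2Q$ and equal to one on $\frac32Q$. Then
\[
 D_x^2\Phi\ge\chi\zeta\widehat H-CH,\qquad
 |D_x^2\Phi|\le C\eta^{-1}\Lambda,\qquad
 |\partial_t^2\Phi|\le Ch|I|^{-2}\le C_j\Lambda .
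\]
Since $\varrho\Lambda\le\bT:H$, we obtain
\[
 \int_{\frac32Q}\bT:\widehat H\le C_j\int_{2Q}\bT:H
 +C\eta^{-1}\Lambda\int_{2Q}|\Sigma| .
\]
For a heavy cell,
$\Lambda^2|Q|\le\Lambda|E|\le|E|\det H\le\eta^{-d/2}f(D_Q)$. The
Cauchy--Schwarz inequality therefore gives
\[
 \sum_{Q\text{ heavy}}\Lambda\int_{2Q}|\Sigma|
 \le C_j\eta^{-d/4}\|\Sigma\|_2 .
\]
On the other cells, $\widehat H=H$. Summing \eqref{eq:children} yields
$X_{j+1}\le C_j(X_j+\eta^{-2}\|\Sigma\|_2)$.
\end{proof}

\subsection{The momentum bound}

Set $s_0=2/(2\gamma+1)$ if $d=2$, and $s_0=11/(8\gamma+2)$ if $d=3$. In the
range \eqref{eq:range} we have $s_0<1$.

\begin{proposition}\label{prop:mom}
Let $s_0<s<1$, and let $\mathcal K\subset(0,\infty)\times\Omega$ be
compact. For all large $n$ and all $v\in L^2_tH^s(\R^d)$,
\begin{equation}\label{eq:mombound}
 \int_{\mathcal K}|m_n||v|\le C_{\mathcal K,s}\|v\|_{L^2_tH^s_x}.
\end{equation}
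\end{proposition}

\begin{proof}
We omit $n$. Let $\phi=\omega^2$ be a spatial mollifier, with
$\omega\in C_c^\infty$ and $\omega(0)\ne0$. A subscript $r$ denotes
mollification at a small scale $r$. Put $e=\rho|u|^2$. By
\eqref{eq:unif}, Proposition~\ref{prop:cells} applies near $\mathcal K$,
with uniformly bounded norms, to
\[
 \varrho=\rho_r,\qquad\bT=(\rho u\otimes u)_r+(p_r+1)\Id,\qquad
 \Sigma=\bS(u)_r .
\]
We have $p_r\ge\rho_r^\gamma$ and $\rho_r+e_r\le Cr^{-d}$. Moreover,
$|\nabla\phi_r|\le Cr^{-1-d/2}\phi_r^{1/2}$. The continuity equation and
the Cauchy--Schwarz inequality then show that $\sqrt{\rho_r}$ is Lipschitz
in $(t,x)$, with constant $Cr^{-1-d/2}$.

For $R\ge1$, let $F=\mathcal K\cap\{\rho_r\ge R\}$ and $Y=\int_Fe_r$.
Suppose that $Y>0$. Then $\rho_r\ge R/4$ within distance $2\tau$ of $F$,
where $\tau=cR^{1/2}r^{1+d/2}\le Cr$. Apply Proposition~\ref{prop:cells}
with $f=Y^{-1}e_r\one_F$ and $\ell=cr^{1+d/2}$. If $f_Q:=f(D_Q)>0$, then
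\[
 \int_Qe_r\ge Yf_Q,\qquad \int_Qp_r\ge cR^\gamma r^dYf_Q,\qquad
 \int_Qp_r\ge cR^\gamma|E|\min\{|I|,\tau\}.
\]
Also $\bT:H\ge\lambda_{\min}(H)e_r+\Lambda p_r$ and
$\det H\le\lambda_{\min}(H)\Lambda^{d-1}$. Put $Z=R^\gamma r^dY$. If
$|I|\ge\tau$, we use the last pressure bound once and the other one $d-2$
times:
\[
 \int_Q\bT:H\ge\Big[\det H\int_Qe_r\Big(\int_Qp_r\Big)^{d-1}\Big]^{1/d}
 \ge cf_Q\big(Z^{d-1}\tau r^{-d}\big)^{1/d}.
\]
If $|I|<\tau$, then $\Lambda\ge c/\tau$, and $\int_Q\bT:H\ge cf_QZ/\tau$.
Sum over $Q$, and use \eqref{eq:cells2} and $\tau\le Cr$. For every
$\varepsilon>0$ this gives
$Z\le C_\varepsilon r^{-\varepsilon}(r^d/\tau)^{1/(d-1)}$, that is,
\[
 Y\le C_\varepsilon R^{-a}r^{-b-\varepsilon},\qquad
 (a,b)=\begin{cases}(\gamma+\frac12,2),&d=2,\\
 (\gamma+\frac14,\frac{11}4),&d=3.\end{cases}
\]
We also have $Y\le C$. Since $a>1$, integration in $R$ yields
\[
 \int_{\mathcal K}(|m|_r)^2\le\int_{\mathcal K}\rho_re_r
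 \le C_\varepsilon r^{-(b+\varepsilon)/a},\qquad \frac ba=2s_0 .
\]
The Bessel kernel $\mathcal G_s$ is positive. It is bounded by a function
in $L^2$ plus $C\sum r^s\phi_r$, the sum being over small dyadic $r$. The
last estimate, on a slightly larger compact set, therefore bounds
$\mathcal G_s*(\one_{\mathcal K}|m|)$ in $L^2_{t,x}$. Writing
$v=\mathcal G_s*g$ with $g\in L^2$ proves \eqref{eq:mombound}.
\end{proof}

\section{Effective viscous flux and density compactness}\label{sec:flux}

We now deduce compactness from \eqref{eq:mombound}. This section adapts
known arguments. The use of a fractional momentum bound follows
\cite{PW,LZ}. The variance argument, which allows $\gamma=1$, is due to Yu
\cite{Yu}.

\subsection{Momentum and convection}

Let $T_k(z)=kT_1(z/k)$, where $T_1$ is smooth and concave, equals $z$ on
$[0,1]$, and equals $2$ on $[3,\infty)$. Put $a_k(z)=zT_k'(z)-T_k(z)$. We
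extend $(\rho_n,u_n)$ to $t<0$ by $(\rho_{0,n},0)$. Then \eqref{eq:mass}
and \eqref{eq:ren} hold across $t=0$.

Along a subsequence, $(\rho_n,m_n)\rightharpoonup(\rho,m)$ in $L^1$,
$u_n\rightharpoonup u$ in $L^2_tH^1_0$, and $\rho_n$ generates a Young
measure. Let $X$ be its coordinate variable and $\E$ the expectation. Put
$t_k=\E T_k(X)$, so that $t_k\uparrow\rho$. Let $h_k$ and $S_k$ be the weak
$L^2$ limits of $T_k(\rho_n)\dv u_n$ and $a_k(\rho_n)\dv u_n$.

By \eqref{eq:ren}, $T_k(\rho_n)\to t_k$ in $C_tH^{-1}_x$. Hence
$T_k(\rho_n)u_n\rightharpoonup t_ku$, and
\begin{equation}\label{eq:tk}
 \partial_tt_k+\dv(t_ku)=-S_k .
\end{equation}
Furthermore,
$\|m_n-T_k(\rho_n)u_n\|_{L^1(Q_T)}^2\le C\int_{Q_T\cap\{\rho_n>k\}}\rho_n$,
which tends to zero with $1/k$, uniformly in $n$. Thus $m=\rho u$. By lower
semicontinuity, $\rho|u|^2\in L^\infty_tL^1_x$, and $m$ satisfies
\eqref{eq:mombound}.

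Fix $s_0<s<s'<1$ and $\varphi\in C_c^\infty(Q_T)$. The sequence
$\varphi m_n$ is bounded in $L^2_tH^{-s}_x$, and its time derivative is
bounded in $L^2_tH^{-3}_x$. By the Aubin--Lions lemma, it converges in
$L^2_tH^{-s'}_x$. By \eqref{eq:mombound}, the duality pairings are Lebesgue
integrals. Therefore
\begin{equation}\label{eq:pair}
 \int\varphi m_n\cdot v_n\to\int\varphi m\cdot v
 \qquad\text{if }v_n\rightharpoonup v\text{ in }L^2_tH^{s'}_{\rm loc}.
\end{equation}
In particular, $\rho_nu_n\otimes u_n\to\rho u\otimes u$ in distributions.

\subsection{The localized momentum identity}

Put $\mathcal A=\nabla\Delta^{-1}$, $\mathcal R_{ij}=\partial_j\mathcal A_i$,
$\nu=2\mu+\lambda$, $q=d/(1-s')$ and $1/a=1/2+1/q$. Then $q>d$ and
$W^{1,a}\subset H^{s'}$. The commutator
$\mathcal C_i(u,b)=u_j\mathcal R_{ij}b-\mathcal R_{ij}(u_jb)$ satisfies
\cite{CM,Lions}
\begin{equation}\label{eq:CM}
 \|\mathcal C(u,b)\|_{W^{1,a}}\le C\|u\|_{H^1}\|b\|_{L^q}.
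\end{equation}

Suppose that $(m,u)$ solves the momentum equation with a pressure $p$, and
satisfies the bounds \eqref{eq:unif} and \eqref{eq:mombound}. Let $b$ be
bounded, with compact spatial support, and let
$\partial_tb+\dv(bu)=g\in L^2$. Testing with $\varphi\mathcal Ab$ gives
\begin{equation}\label{eq:lions}
\begin{aligned}
 \int\varphi(p-\nu\dv u)b
 ={}&-\int\varphi m\cdot\big(\mathcal C(u,b)+\mathcal Ag\big)
 +2\mu\int u_i\big(b\,\partial_i\varphi-\mathcal R_{ij}b\,\partial_j\varphi\big)\\
 &-\int\big[m\,\partial_t\varphi+(m\otimes u+p\,\Id-\bS(u))\nabla\varphi\big]
 \cdot\mathcal Ab .
\end{aligned}
\end{equation}
To justify this, first mollify $b$ in space. By the commutator lemma of
\cite{DL}, the mollified function solves the same equation with a source
converging to $g$ in $L^2_tL^a_x$. The first term on the right then
converges by \eqref{eq:mombound} and \eqref{eq:CM}. The other terms
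converge because the mollified functions converge boundedly almost
everywhere, and their potentials converge uniformly.

Let $\varphi\ge0$, and let $\chi\in C_c^\infty(\Omega)$ equal one on the
spatial support of $\varphi$. Apply \eqref{eq:lions} to the $n$th solution
with $b=\chi(1+T_k(\rho_n))^{1/q}$. Uniformly in $n$ and $k$, the functions
$b$, $g$ and $\mathcal Ab$ are bounded in $L^\infty_tL^q_x$, $L^2_tL^a_x$
and $L^\infty$, respectively. Letting $k\to\infty$, we find
\[
 \int\varphi\,p_n\,\rho_n^{1/q}\le C_\varphi .
\]
So $\delta_n\rho_n^\beta\to0$ and $\rho_n^\gamma\rightharpoonup\E X^\gamma$
in $L^1_{\rm loc}$. The limit solves the momentum equation with pressure
$\E X^\gamma$.

Next take $b_n=\chi T_k(\rho_n)$ and $b=\chi t_k$, with $k$ fixed. Then
$b_n\to b$ and $\mathcal Rb_n\to\mathcal Rb$ in $C_tH^{-1}_x$. Also
$\mathcal Ab_n\to\mathcal Ab$ locally uniformly, and the sources converge
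weakly in $L^2$. It follows that
$\mathcal C(u_n,b_n)\to\mathcal C(u,b)$ in distributions, and hence weakly
in $L^2_tW^{1,a}_x$. By \eqref{eq:pair}, the right side of
\eqref{eq:lions} converges to the same expression for the limit. Comparing
the left sides gives
\begin{equation}\label{eq:flux}
 C_k:=\Cov(X^\gamma,T_k(X))=\nu(h_k-t_k\dv u)\qquad\text{a.e. in }Q_T .
\end{equation}

\subsection{Renormalization and entropy closure}

\begin{proposition}\label{prop:strong}
The limit satisfies \eqref{eq:ren}, and $\rho_n\to\rho$ in $L^1(Q_T)$.
\end{proposition}

\begin{proof}
Let $X'$ be an independent copy of $X$, and put
$\Delta_k=T_k(X)-T_k(X')$. Then
\[
 V_k:=\Var T_k(X)=\tfrac12\E\Delta_k^2,\qquad
 C_k=\tfrac12\E\big[(X^\gamma-X'^\gamma)\Delta_k\big]
 \ge\tfrac12\E|\Delta_k|^{\gamma+1}.
\]
Both sequences increase with $k$. Moreover, $V_k\le C_k+\frac12$ and
$V_k\uparrow V:=\Var X$. By \eqref{eq:flux},
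\[
 \int_{Q_T}C_k=\nu\lim_n\int_{Q_T}(T_k(\rho_n)-t_k)\dv u_n
 \le C\Big(\int_{Q_T}V_k\Big)^{1/2}.
\]
Hence $V\in L^1(Q_T)$.

Let $b'=0$ on $[M,\infty)$, and let $k>2M$. On $\{t_k\le M\}$ we have
\[
 |a_k(X)|\le T_k(X)\one_{\{X>k\}}\le2|T_k(X)-t_k| .
\]
So $\E a_k(X)^2\le4V$ on this set. Also $\E a_k(X)^2\to0$ wherever $V$ is
finite. By dominated convergence,
\[
 \|b'(t_k)S_k\|_{L^1(Q_T)}^2\le C\int_{Q_T\cap\{t_k\le M\}}\E a_k(X)^2
 \longrightarrow0 .
\]
Since $t_k$ is bounded, \eqref{eq:tk} can be renormalized \cite{DL}.
Letting $k\to\infty$ gives \eqref{eq:ren}. The initial value is included,
because the equations hold across $t=0$.

The function $B_k(z)=-z\int_z^\infty T_k(y)y^{-2}dy$ is bounded, continuous
and convex, and $zB_k'-B_k=T_k$. It may be used in \eqref{eq:ren}: take
$b=B_k(\cdot+\eta)$ and note that $b$ and $zb'-b$ converge uniformly as
$\eta\to0$. Integrate the resulting identities for $\rho_n$ and for $\rho$
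in space, and let $n\to\infty$. By \eqref{eq:flux}, for almost every $t$,
\[
 \int_\Omega\big(\E B_k(X)-B_k(\rho)\big)(t)+\frac1\nu\int_{Q_t}C_k
 =\int_{Q_t}(T_k(\rho)-t_k)\dv u .
\]
The first term is nonnegative. The right side tends to zero, because
$|T_k(\rho)-t_k|^2\le V$ and $T_k(\rho)-t_k\to0$ almost everywhere. As
$C_k$ is nonnegative and increasing, $C_k=0$ for every $k$. The Young
measure is thus a Dirac mass, and uniform integrability gives convergence
in $L^1$.
\end{proof}

\section{Subsolutions and nonnegative stresses}\label{sec:sub}

In this section and the next, $d=3$ and $1\le\gamma<9/8$. We formulate the
perturbation step and prove two elementary lemmas. For a symmetric matrix,
$|\cdot|$ is the trace norm.

\begin{definition}\label{def:sub}
A \emph{subsolution} on $[0,T]$ is a triple $(\rho,u,R)$ that satisfies
\eqref{eq:mass} and
\[
 \partial_t(\rho u)+\dv\big(\rho u\otimes u+\rho^\gamma\Id-\bS(u)+R\big)=0
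 \qquad\text{in }Q_T,
\]
and has the following regularity. The functions $\rho$ and $u$ are
Lipschitz on $[0,T]\times\R^3$ and have continuous spatial gradients. We
have $\inf\rho>0$, and $u$ vanishes outside a compact subset of $\Omega$.
The field $R$ is symmetric, nonnegative, and piecewise continuous in $t$
with values in $C(\overline\Omega)$.
\end{definition}

Statements about $R$ ignore finitely many times. For a subsolution we put
$\bK=\rho u\otimes u$ and
\[
 \mathcal F(t)=\mathcal E(t)+\frac12\int_\Omega\tr R(t)\,dx .
\]
The next proposition converts a fixed fraction of $R$ into kinetic energy.

\begin{proposition}[Perturbation step]\label{prop:step}
There is $c_*=c_*(\gamma)>0$ with the following property. Let $(\rho,u,R)$
be a subsolution and $\Gamma$ a positive definite matrix. Let
$I\times Q\subset Q_T$ be a closed box on which $R\ge\Gamma$, where $Q$ is
a cube with edges along eigenvectors of $\Gamma$. For every $\eta>0$ there
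is a subsolution $(\rho',u',R')$, with $(\rho',u')=(\rho,u)$ near $t=0$ and
$t=T$, such that
\begin{gather}
 \rho'\ge\rho-\eta,\qquad R'\ge R-\Gamma\one_{I\times Q},\label{eq:step1}\\
 \sup_t\big(\|\rho'-\rho\|_{L^{6/5}}+\|\nabla(u'-u)\|_{L^2}
 +|\mathcal F'-\mathcal F|\big)\le\eta,\label{eq:step2}\\
 c_*|I||Q|\tr\Gamma\le\int_{Q_T}\tr(\bK'-\bK)
 \le\int_{Q_T}|\bK'-\bK|\le|I||Q|\tr\Gamma .\label{eq:step3}
\end{gather}
\end{proposition}

Any symmetric divergence-free field may be added to $R$. We use this
freedom to spread out the negative part of a concentrated error.

\begin{lemma}[Spreading an error]\label{lem:truss}
Let $0<\kappa\le1$ and $0<s\le\varrho$. There is a smooth, symmetric,
divergence-free field $W$, supported in $\{|x|\le2\varrho\}$, such that
\[
 |W|\le C_\kappa(\varrho/s)^\kappa(s+|x|)^{-2}\ \text{ on }\R^3,\qquad
 W\ge(s+|x|)^{-2}\Id\ \text{ for }|x|\le\varrho .
\]
\end{lemma}

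\begin{proof}
Let $g=(s^2+|x|^2)^{\kappa/2}\chi(x/\varrho)$, where $\chi$ is a standard
cutoff. Put $W=\kappa^{-2}s^{-\kappa}(\Delta g\,\Id-D^2g)$. This field is
divergence-free and satisfies the upper bound. For $r=|x|\le\varrho$, the
eigenvalues of $\Delta g\,\Id-D^2g$ are
\[
 2\kappa(s^2+r^2)^{\kappa/2-1}\qquad\text{and}\qquad
 \kappa(2s^2+\kappa r^2)(s^2+r^2)^{\kappa/2-2}.
\]
Both are at least $\kappa^2s^\kappa(s+r)^{-2}$.
\end{proof}

Fix an even function $b_0\in C_c^\infty(-1,1)$, nonincreasing on
$[0,\infty)$, whose integer translates sum to one. Put
$b(x)=b_0(x_1)b_0(x_2)b_0(x_3)$ and $b_s=s^{-3}b(\cdot/s)$. The
Landau--Kolmogorov inequality on half-lines, together with the monotonicity
of $b_0$, gives
\begin{equation}\label{eq:flat}
 |\nabla b|\le C_k\,b^{1-1/k}\qquad\text{for every }k\ge2 .
\end{equation}

\begin{lemma}[One droplet]\label{lem:one}
Let $y(t)\in\R^3$ and $s(t)\in(0,h]$ be of class $W^{2,\infty}$. Put
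$\varrho=b_s(x-y)$ and $V=\dot y+(\dot s/s)(x-y)$. Then
\[
 \partial_t\varrho+\dv(\varrho V)=0,\qquad
 \partial_t(\varrho V)+\dv(\varrho V\otimes V)=\ddot y\,b_h(x-y)+\dv E,
\]
where $E$ is symmetric and
$|E|\le C(|\ddot y|+|\ddot s|)(s+|x-y|)^{-2}\one_{\{|x-y|\le2h\}}$.
\end{lemma}

\begin{proof}
The density $\varrho$ is the image of $b(\zeta)\,d\zeta$ under
$\zeta\mapsto y+s\zeta$. This gives the first identity. It also shows that
the left side of the second equals $(\ddot y+(\ddot s/s)(x-y))\varrho$.

Take $y=0$ at the time considered. Since $b_0$ is even, $xb=\dv\mathbb B$
for a smooth diagonal field $\mathbb B$ supported in $[-1,1]^3$. Hence
$(\ddot s/s)xb_s=\dv(s\ddot s\,\mathbb B_s)$, and
\[
 b_s-b_h=\dv\dv\Phi,\qquad\Phi=\int_s^hr\,\mathbb B_r\,dr,\qquad
 |\nabla\Phi|\le C(s+|x|)^{-2}.
\]
It remains to take
$E=s\ddot s\,\mathbb B_s+\ddot y\otimes\dv\Phi+\dv\Phi\otimes\ddot y
-(\ddot y\cdot\nabla)\Phi$.
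\end{proof}

\section{The droplet perturbation}\label{sec:drop}

This section proves Proposition~\ref{prop:step}. We choose coordinates in
which $\Gamma$ is diagonal and $Q=[0,\ell_0]^3$.

The construction has one large parameter $A\in4\mathbb N$. It also involves
$\varepsilon=1/100$ and two fixed integers $N$ and $J$. Put
\[
 w=|I|A^{-N},\qquad \ell_j=\ell_0A^{-j}.
\]
Constants in $\lesssim$ and $\approx$ may depend on everything except $A$,
and $o(1)$ refers to $A\to\infty$. We write $X\la Y$ if $X\lesssim A^pY$
for an \emph{absolute} exponent $p$, independent of $N$ and $J$. Only
finitely many such exponents occur. We fix $N$ larger than all the
corresponding ratios $p/\varepsilon$, so that $X\la w^\varepsilon$ implies
$X=o(1)$. We then fix $J\ge2N/(9-8\gamma)$, so that
\begin{equation}\label{eq:J}
 \ell_J^{\,9-8\gamma}\lesssim w^2 .
\end{equation}
This is the only use of the strict inequality $\gamma<9/8$.

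\subsection{Concentrating the stress}

We define a tree of boxes $\fn=I_\fn\times Q_\fn$, called \emph{nodes}. The
nodes of level $0$ are obtained by cutting $I$ into intervals of length $w$
and keeping the cube $Q$.

Put $n=(A/2)^3$, and let $\fn$ have level $j<J$. Cut $\frac12Q_\fn$ into
$n$ cubes $Q'$ of side $\ell_{j+1}$, and cut $\frac12I_\fn$ into $2n$ equal
intervals. Group these intervals into $n$ pairs, symmetric about the
midpoint, and assign one pair to each cube $Q'$. Denote the union of that
pair by $I(Q')$. This defines the $2n$ children of $\fn$. Nodes of level
$J$ are \emph{leaves}. The intervals of level $j$ do not overlap, and their
length is
\[
 \tau_j=w(4n)^{-j}\approx w\ell_j^3 .
\]

Fix a smooth function $0\le\varphi\le1$, compactly supported in the open
unit cube and equal to one on the concentric cube of side $2/3$. Let
$\varphi_{Q'}$ be its rescaling to a cube $Q'$. Fix a nonzero function
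$0\le\sigma\in C_c^\infty(\frac14,\frac34)$, symmetric about $\frac12$ and
monotone on each side, with $\sigma'^2\le\frac12$. On a leaf, $\sigma$ and
its derivatives are evaluated at the time variable that maps $I_\fn$
affinely onto $[0,1]$.

Put $\Gamma_j=(n/2)^j\Gamma$. The eigenvalues of $\Gamma_j$ are
$\approx\ell_j^{-3}$. Define
\[
 D_\fn=\begin{cases}
 \frac12\Gamma_j\sum_{Q'}\big(n\one_{I(Q')}-\one_{\frac12I_\fn}\big)\varphi_{Q'},
 &j<J,\\[1mm]
 -\Gamma_J\,\sigma'^2\,\varphi_{\frac12Q_\fn},&j=J .\end{cases}
\]
Let $P_\fn=\Gamma_j\one_{I_\fn}\varphi_{Q_\fn}$. For every node,
$P_\fn+D_\fn-\sum_{\fn'\text{ child of }\fn}P_{\fn'}\ge\frac12P_\fn$.
Summing over the tree gives
\begin{equation}\label{eq:reserve}
 R+\sum_\fn D_\fn\ge R-\Gamma\one_{I\times Q}
 +\frac12\sum_\fn\Gamma_j\one_{I_\fn\times\frac23Q_\fn}.
\end{equation}
We call the last term belonging to $\fn$ its \emph{reserve}. It will absorb
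the errors created in that node.

If $j<J$, then $\int D_\fn\,dx=0$ at each time. Hence
\begin{equation}\label{eq:k}
 k(t):=-\sum_\fn\int\tr D_\fn\,dx\ge0,\qquad k\lesssim1,\qquad
 \int k\,dt=2c_*|I||Q|\tr\Gamma,
\end{equation}
where $2c_*=\frac18\,32^{-J}\int\varphi\int\sigma'^2<\frac12$. This defines
$c_*$. Our aim is to perturb $(\rho,u)$ so that $R$ changes to
$R+\sum D_\fn$, up to admissible errors.

\subsection{The coarse levels}

Call a level \emph{coarse} if $\ell_j>w^{2/5}$, and \emph{fine} otherwise.
By \eqref{eq:J}, the level $J$ is fine. For a coarse node, $D_\fn$ has mean
zero in time and is even about the midpoint of $I_\fn$. It therefore has a
second time primitive supported in $I_\fn$. Let $\mathcal Z$ be the sum of
these primitives, and put
\[
 \tilde\rho=\rho+\dv\dv\mathcal Z,\qquad
 \tilde m=m-\dv\partial_t\mathcal Z,\qquad \tilde u=\tilde m/\tilde\rho .
\]
The continuity equation is preserved, and
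$\partial_t(\tilde m-m)=-\dv\sum_{\rm coarse}D_\fn$. Since
$|\nabla^lD_\fn|\la\ell_j^{-3-l}$ for $l\le3$, we have
\begin{gather*}
 \|\tilde\rho-\rho\|_{C^1_x}\la w^2,\qquad |\tilde m-m|\la w^{3/5},\\
 |\nabla(\tilde m-m)|\la w^{1/5},\qquad
 |\partial_t(\tilde m-m)|\la w^{-8/5}.
\end{gather*}
Interpolating the second and fourth bounds gives
\begin{equation}\label{eq:holder}
 |\tilde u(t,x)-\tilde u(t',x')|\la|x-x'|+w^{-2/15}|t-t'|^{1/3}.
\end{equation}

\subsection{The droplets of a fine node}

Fix a fine node $\fn$ of level $j$, with center $(t_\fn,x_\fn)$. Write
$\ell=\ell_j$, $\tau=\tau_j$ and $\bar u=\tilde u(t_\fn,x_\fn)$. Set
\begin{gather*}
 L_0=\ell A^{-5},\qquad h=\ell A^{-10},\qquad s_{\max}=\ell A^{-11},\\
 \fm=w^{5/3}\ell^4,\qquad s_*=w^{2/3+\varepsilon}\ell^2,\qquad
 \tau_*=w^{2/3-\varepsilon}\ell .
\end{gather*}
For large $A$ we have $\tau<\tau_*\le w$ and $s_*<s_{\max}$.

The field $D_\fn$ is a sum of terms $q(t)\varphi_{Q'}\,e\otimes e$, where
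$e$ is a coordinate vector and $|q|\lesssim A^3\ell^{-3}$. At a leaf, we
split each term in two, using
\[
 -\sigma'^2=(1+\sigma)\sigma''-\tfrac12\big((1+\sigma)^2\big)'' .
\]
We call the terms $q=(e\cdot\Gamma_Je)(1+\sigma)\sigma''$ \emph{fast}, and
all other terms \emph{slow}. For a slow term, $q$ is supported in
$\frac12I_\fn$, is even about the midpoint, and has mean zero.

To each term we attach a mass $\fm'$, a radius $r$, and a function $L(t)$
equal to $L_0$ outside $\frac12I_\fn$:
\[
\begin{array}{llll}
 \text{slow:}&\fm'=\fm,&r=w^{4/3+\varepsilon}\ell^4,
 &\ddot L=\dfrac{h^3q}{2\fm L_0};\\[3mm]
 \text{fast:}&\fm'=\dfrac{(e\cdot\Gamma_Je)h^3\tau^2}{2L_0^2},
 &r=w^{2+\varepsilon}\ell^4,&L=L_0(1+\sigma).
\end{array}
\]
For a slow term, $|\dot L|\la w^{-2/3}\ell^{-2}$ and
$|L-L_0|\la w^{1/3}\ell$. For a fast term, $|\dot L|\la w^{-1}\ell^{-2}$
and $\fm'\la w^2\ell^4$, so that $\fm'\le\fm$. In both cases,
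\begin{equation}\label{eq:L}
 2\fm'h^{-3}L\ddot L=q+o(\ell^{-3}),\qquad
 \fm'|\ddot L|\lesssim A^{-2}\ell^{-3}h^2,\qquad
 \dot L^2r\la w^\varepsilon .
\end{equation}

Next choose a smooth radius $s(t)$ for the term. It equals $r$ on
$\frac12I_\fn$ and lies in $[r,s_*]$ on $I_\fn$. It lies in
$[s_*,s_{\max}]$ outside $I_\fn$, and equals $s_{\max}$ when
$\dist(t,I_\fn)\ge\tau_*$. By interpolating $\log s$, we arrange that
\begin{equation}\label{eq:s}
 |\dot s/s|+|\ddot s/s|^{1/2}\la
 \begin{cases}\tau^{-1}&\text{on }I_\fn,\\
 \tau_*^{-1}&\text{outside }I_\fn.\end{cases}
\end{equation}

For each term, each $z\in h\Z^3$ with $\varphi_{Q'}(z)>0$, and each sign,
we introduce a \emph{droplet} $i$. Its mass is $\fm_i=\fm'\varphi_{Q'}(z)$,
its radius is $s_i=s$, and
\begin{gather*}
 y_i=z\pm L(t)e+(t-t_\fn)\bar u,\\
 \rho_i=\fm_ib_{s_i}(x-y_i),\qquad V_i=\dot y_i+(\dot s_i/s_i)(x-y_i).
\end{gather*}
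Let $B_i=y_i+[-s_i,s_i]^3$. We take the mass of the droplet from the fluid
by subtracting
\[
 \rho_i^0=\fm_ib_{s_{\max}}\big(x-z\mp L_0e-(t-t_\fn)\bar u\big),
\]
which moves with the constant velocity $\bar u_i=\bar u$.

The droplet is \emph{active} on $I_\fn$, and \emph{idle} when
$0<\dist(t,I_\fn)<\tau_*$. At all other times $\rho_i=\rho_i^0$ and
$V_i=\bar u_i$, and we omit it from all sums. Summing over all fine nodes,
we define
\begin{align*}
 \rho_a&=\tilde\rho-\sum\rho_i^0,&
 \rho_au_a&=\tilde m-\sum\rho_i^0\bar u_i,\\
 \rho'&=\rho_a+\sum\rho_i,&
 \rho'u'&=\rho_au_a+\sum\rho_iV_i .
\end{align*}
By Lemma~\ref{lem:one}, these fields satisfy the continuity equation
exactly.

\begin{lemma}[Counting and separation]\label{lem:count}
At each time, a level has $\la1$ active droplets and $\la\tau_*/\tau$ idle
droplets. A ball of radius $\la\ell$ meets $\la1$ droplets of that level.
If the levels of $i$ and $i'$ differ by at least $10$, the supports of
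$\rho_i+\rho_i^0$ and $\rho_{i'}+\rho_{i'}^0$ are disjoint, and so are
$B_i$ and $B_{i'}$.
\end{lemma}

\begin{proof}
Each node has $\la1$ droplets, and they stay within distance $o(\ell)$ of
$\frac12Q_\fn$. During one interval of level $0$, a given cube belongs to
at most $2^J$ nodes. Since $\tau_*\le w$, the counts follow.

Let $j+10\le J$. The droplets of level $j$ are slow, and $|L-L_0|$,
$\tau_*$ and $s_{\max}$ are all $o(h)$. Since $L_0\in h\Z$, their supports
stay within distance $o(h)$ of the lattice $h\Z^3$. On the other hand, the
supports belonging to levels $j'\ge j+10$ lie in sets $\frac23Q_{\fn'}$,
where $\fn'$ has level $j+10$. Each such $Q_{\fn'}$ is a cube of the
lattice $h\Z^3$, so these sets have distance at least $h/6$ from it.
\end{proof}

In particular, each $B_i$ meets $\la1$ other sets $B_{i'}$. Since
$\fm s_{\max}^{-4}\la w^{5/3}$, we also have
\begin{equation}\label{eq:amb}
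 \sup_t\big(\|\rho_a-\rho\|_{C^1_x}+\|u_a-u\|_{C^1_x}\big)=o(1).
\end{equation}
Thus $\rho'\ge\rho-o(1)$. The pair $(\rho',u')$ has the regularity required
in Definition~\ref{def:sub}. It agrees with $(\rho,u)$ outside $Q$, and at
times farther than $w$ from $I$. Finally, each level contributes to
$\|\sum\rho_i\|_{6/5}$ at most
\[
 \la\fm\,(w^{2+\varepsilon}\ell^4)^{-1/2}+(\tau_*/\tau)\,\fm s_*^{-1/2}
 \lesssim w^{1/2}.
\]
Hence $\sup_t\|\rho'-\rho\|_{6/5}=o(1)$.

\subsection{The velocity gradient}

Put $v_i=V_i-u_a$, so that $u'-u_a=\sum\rho_iv_i/\rho'$. On $B_i$ we have
$|\bar u_i-\tilde u|\la\ell^{1/3}$ by \eqref{eq:holder}, and
$|\tilde u-u_a|\la\ell$ by Lemma~\ref{lem:count}. Therefore
\[
 |v_i|+s_i|\nabla v_i|\la\ell^{1/3}+|\dot L|+|\dot s_i|\qquad\text{on }B_i .
\]
Define
\[
 \alpha_i=\min\{1,\fm s_i^{-3}\},\qquad
 U_i=\alpha_i\big(\ell^{1/3}+|\dot L|+|\dot s_i|\big).
\]
Clearly $\rho_i/\rho'\lesssim\alpha_i$. We claim that
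$|\nabla\rho_i|/\rho'\la\alpha_i/s_i$. This is immediate if
$\fm s_i^{-3}\le1$. Otherwise, \eqref{eq:flat} gives
$|\nabla\rho_i|/\rho'\lesssim s_i^{-1}(\fm s_i^{-3})^{1/k}$. The last
factor is $\lesssim A$ if $k$ is large in terms of $N$ and $J$.
Differentiating the quotient, we obtain
\begin{equation}\label{eq:grad}
 |\nabla(u'-u_a)|\la\sum_iU_i\sum_{i'}s_{i'}^{-1}\one_{B_i\cap B_{i'}} .
\end{equation}
The inner sum includes $i'=i$, and has $\la1$ nonzero terms. Let
$\bar s=\min\{s_i,s_{i'}\}$. The term $(i,i')$ is at most
$U_is_i\bar s^{-2}$, and it is supported in a cube of side $2\bar s$. Its
squared $L^2$ norm is $\lesssim U_i^2s_i$.

For an active droplet, $\dot L\ne0$ only when $s_i=r$. By \eqref{eq:L} and
\eqref{eq:s},
\begin{equation}\label{eq:Uact}
 U_i^2s_i\la s_*+\dot L^2r+s_*^3\tau^{-2}\la w^\varepsilon,\qquad
 U_is_i\la1 .
\end{equation}
For an idle droplet, $\dot L=0$. We use $\ell^{1/3}\le\fm^{1/3}/\tau_*$,
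and $\alpha_is_i^l\le\fm^{l/3}$ for $l=1,2,3$. This gives
\begin{equation}\label{eq:Uidle}
 U_i^2s_i\la\fm\tau_*^{-2},\qquad
 U_is_i\la\fm^{2/3}\tau_*^{-1}\le w^{4/9}\ell^{5/3}.
\end{equation}
Now $(\tau_*/\tau)\,\fm\tau_*^{-2}\approx w^\varepsilon$. So
Lemma~\ref{lem:count} and \eqref{eq:grad} give
$\|\nabla(u'-u_a)\|_2^2\la w^\varepsilon$. Together with \eqref{eq:amb},
this shows that $\sup_t\|\nabla(u'-u)\|_2=o(1)$.

\subsection{The new stress}

Apply Lemma~\ref{lem:one} to each droplet, with the scale $h$ of its node.
Denote the resulting error, multiplied by $\fm_i$, by $E_i$. The two
droplets attached to a point $z$ have opposite accelerations. Their forces
$\fm_i\ddot y_i\,b_h(x-y_i)$ add up to
\[
 -\dv\Big[\fm'\varphi_{Q'}(z)\,\ddot L\;e\otimes e
 \int_{-L}^Lb_h\big(x-z-(t-t_\fn)\bar u-\xi e\big)\,d\xi\Big].
\]
Let $\widetilde D_\fn$ be the sum of these brackets over the node. We have
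$\sum_zh^3b_h(\cdot-z)=1$. The function $\varphi_{Q'}$ varies by
$O(A^{-4})$ over distances $O(L_0+\tau)$. Hence \eqref{eq:L} gives
\begin{equation}\label{eq:Dtilde}
 |\widetilde D_\fn-D_\fn|\le o(\ell^{-3})\,\one_{I_\fn\times\frac23Q_\fn}.
\end{equation}

By the Cauchy--Schwarz inequality, the mixing stress
\[
 \bM=\rho_au_a\otimes u_a+\sum\rho_iV_i\otimes V_i-\rho'u'\otimes u'
\]
is nonnegative. Now add all the momentum balances. We find that
$(\rho',u',R')$ solves the equation in Definition~\ref{def:sub} with
\begin{equation}\label{eq:Rnew}
 R'=R+\sum_\fn D_\fn+\bM+\mathcal X+\mathcal W .
\end{equation}
Here $\mathcal W$ is any symmetric divergence-free field, and
\begin{align*}
 \mathcal X&=\mathcal X_0+\sum_{\rm fine}(\widetilde D_\fn-D_\fn)-\sum E_i
 -(\rho'^\gamma-\rho_a^\gamma)\Id+\bS(u'-u_a),\\
 \mathcal X_0&=\rho u\otimes u-\rho_au_a\otimes u_a
 -\sum\rho_i^0\bar u_i\otimes\bar u_i+(\rho^\gamma-\rho_a^\gamma)\Id
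 +\bS(u_a-u).
\end{align*}

\begin{lemma}[Restoring the sign]\label{lem:sign}
The field $\mathcal W$ can be chosen piecewise constant in time and smooth
in space, in such a way that
\[
 \sup_t\|\mathcal X+\mathcal W\|_{L^1(\Omega)}=o(1),\qquad
 \mathcal X+\mathcal W\ge-\frac12\sum_\fn\Gamma_j
 \one_{I_\fn\times\frac23Q_\fn}.
\]
\end{lemma}

\begin{proof}
We first work at a fixed time. By \eqref{eq:amb}, $\mathcal X_0=o(1)$
uniformly. It is compensated by a constant field $o(1)\Id$. The terms
\eqref{eq:Dtilde} are small compared with the reserves.

A \emph{point error} of strength $F$ and range $\varrho$ is a symmetric
field bounded by $F(s+|x-y|)^{-2}\one_{\{|x-y|\le\varrho\}}$, for some $y$
and some $s\le\varrho$. All radii used below are at least $w^3\ell_J^4$. So
we can fix $\kappa$, depending on $N$ and $J$, such that
$(\varrho/s)^\kappa\lesssim A$ in every case. Add $FW(\cdot-y)$ from
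Lemma~\ref{lem:truss} to a point error. The sum has
\begin{equation}\label{eq:spread}
 L^1\text{ norm }\lesssim AF\varrho,\qquad
 \text{negative part }\lesssim AF\varrho^{-2}\one_{\{|x-y|\le2\varrho\}} .
\end{equation}

We have $0\le\rho'^\gamma-\rho_a^\gamma\la\sum(\rho_i+\rho_i^\gamma)$. By
this bound, \eqref{eq:grad} and Lemma~\ref{lem:one}, the remaining part of
$\mathcal X$ is a sum of $\la1$ point errors for each droplet. They have
range $2h$, and their centers are within $O(h)$ of $y_i$. One of them has
strength $\lesssim\fm'|\ddot L|$. The others have strengths
\begin{equation}\label{eq:strengths}
 \la\ U_is_i+\fm|\ddot s_i|
 +\big(\fm's_i^{-3}+(\fm's_i^{-3})^\gamma\big)s_i^2 .
\end{equation}
The last term, which comes from the pressure, decreases with $s_i$.

\emph{Active droplets.}
Consider first the errors of strength $\lesssim\fm'|\ddot L|$. Within one
node, the balls of radius $4h$ about the droplets overlap $O(1)$ times. By
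\eqref{eq:L} and \eqref{eq:spread}, these errors leave a negative part
$O(A^{-1}\ell^{-3})$, and their total $L^1$ norm is $O(A^{-1})$.

The first two terms in \eqref{eq:strengths} are $\la1$, by \eqref{eq:Uact}
and $\fm s_*\tau^{-2}\lesssim1$. For a slow droplet, the pressure term is
\[
 \lesssim\big(w^{-7/3-3\varepsilon}\ell^{-8}\big)^{9/8}
 w^{8/3+2\varepsilon}\ell^8
 =w^{1/24-11\varepsilon/8}\ell^{-1}\le w^{1/40}\ell^{-1}.
\]
For a fast droplet we use \eqref{eq:J}. Its pressure term is
\[
 \la\big(w^{-4-3\varepsilon}\ell^{-8}\big)^\gamma w^{4+2\varepsilon}\ell^8
 \le w^{-1}\ell^{9-8\gamma}\ell^{-1}\lesssim w\ell^{-1}.
\]
Since $\ell\le w^{2/5}$, all the strengths \eqref{eq:strengths} are
$\la w^{1/40}\ell^{-1}$. There are $\la1$ such errors. Altogether, the
active droplets of $\fn$ leave an $L^1$ norm $o(1)$ and a negative part
$o(\ell^{-3})\one_{\frac23Q_\fn}$. This negative part and
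\eqref{eq:Dtilde} are covered by the reserve of $\fn$.

\emph{Idle droplets.}
No reserve is available for these, and we apply \eqref{eq:spread} twice.
Here $\ddot L=0$ and $s_i\ge s_*$. We have
\[
 \fm|\ddot s_i|\la w^{1/3}\ell^3,\qquad
 (\fm s_*^{-3})^{9/8}s_*^2\le w^{9/10}\ell^{7/4}.
\]
With \eqref{eq:Uidle}, all the strengths \eqref{eq:strengths} are
$\la w^{4/9}\ell^{5/3}$. After one use of \eqref{eq:spread}, the total
$L^1$ norm for the level is
\[
 \la(\tau_*/\tau)\,w^{4/9}\ell^{8/3}\lesssim w^{1/10}.
\]
The negative part is $\la w^{4/9}\ell^{-1/3}$, and it is supported in the
cubes of the nodes that have idle droplets.

Let $l$ be the last level with $\tau_l\ge\tau_*$; it exists because
$\tau_0=w\ge\tau_*>\tau$. The nodes in question descend from at most four
nodes of level $l$, and $\ell_l\la(\tau_*/w)^{1/3}$. The negative part is
therefore a sum of at most four point errors with $s=\ell_l$, range
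$\diam\Omega$, and strength
\[
 \la w^{4/9}\ell^{-1/3}(\tau_*/w)^{2/3}
 =w^{2/9-2\varepsilon/3}\ell^{1/3}\le w^{1/5}.
\]
A second use of \eqref{eq:spread} leaves a negative part that is uniformly
$o(1)$. We remove it by adding a constant field $o(1)\Id$.

Finally, $\mathcal X$ is piecewise continuous in time with values in
$C(\overline\Omega)$. We may thus freeze $\mathcal W$ on the intervals of a
sufficiently fine partition, at the cost of one more field $o(1)\Id$.
\end{proof}

By \eqref{eq:reserve}, \eqref{eq:Rnew} and Lemma~\ref{lem:sign}, we have
$R'\ge R-\Gamma\one_{I\times Q}\ge0$. So $(\rho',u',R')$ is a subsolution,
and \eqref{eq:step1} holds for large $A$.

\subsection{Energy and completion of the proof}

The idle droplets of a level contribute
$\la(\tau_*/\tau)\,\fm\,\ell^2\tau_*^{-2}\lesssim w^\varepsilon$ to
$\sum\int\rho_i|V_i|^2$. The active slow droplets contribute
$\la\fm(1+\dot L^2+s_*^2\tau^{-2})\la w^{1/3}$. For the active fast
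droplets, $V_i=\pm\dot Le$ up to terms that contribute $o(1)$. The choice
of their mass gives
\[
 \sum_{\rm fast}\fm_i\dot L^2
 =\sigma'^2\tr\Gamma_J\sum_zh^3\varphi_{\frac12Q_\fn}(z)=k(t)+o(1).
\]
Hence, uniformly in time,
\begin{equation}\label{eq:kin}
 \bK'-\bK=\sum\rho_iV_i\otimes V_i-\bM+o(1),\qquad
 \sum\int\rho_i|V_i|^2dx=k(t)+o(1).
\end{equation}
Add this to \eqref{eq:Rnew}, take the trace, and integrate over $\Omega$.
The terms $\bM$ and $k(t)$ cancel, so
$\int\tr(\bK'+R')=\int\tr(\bK+R)+o(1)$. The internal energy and the
dissipation also change by $o(1)$, since $\gamma<6/5$. This completes the
proof of \eqref{eq:step2}.

By \eqref{eq:k} and \eqref{eq:kin}, the bounds \eqref{eq:step3} follow once
we show that $\int_{Q_T}\tr\bM=o(1)$. We have
\[
 \tr\bM=\min_{c\in\R^3}\Big(\rho_a|u_a-c|^2+\sum\rho_i|V_i-c|^2\Big).
\]
Outside the supports of the fast droplets with $\dot L\ne0$, take $c=u_a$.
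By the bounds above, this region contributes $o(1)$.

Suppose that these fast droplets are pairwise disjoint, and take $c=V_i$ on
each of them. There, all other densities are
$\la w^{-7/3-3\varepsilon}\ell^{-8}$, and all speeds are
$\la w^{-1}\ell^{-2}$. The total volume is
$\la w^{6+3\varepsilon}\ell^{12}$. The contribution is thus $\la w^{5/3}$.

Two of these droplets can meet only when $\dist(2L,h\Z)\lesssim r$. At such
times we take $c=u_a$ everywhere, which gives
$\int\tr\bM\,dx\lesssim\sigma'^2+o(1)$. The corresponding values of
$\sigma$ form a set of measure $O(r/h)$. Since $\sigma$ is monotone on each
half of its domain, these times contribute $O(r/h)$ to
$\int_0^1\sigma'^2$. Hence $\int_{Q_T}\tr\bM=o(1)$, and
Proposition~\ref{prop:step} is proved.\qed

\section{Energy admissibility and global existence}\label{sec:proofs}

We first complete the proofs above the threshold.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
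A diagonal extraction makes Section~\ref{sec:flux} valid for all $T$. It
gives the stated convergences, the continuity equation and \eqref{eq:ren}.
It also gives the momentum equation for $t>0$, with
$\E X^\gamma=\rho^\gamma$. By \eqref{eq:unif}, a time layer $(0,\eta)$
contributes $O(\eta^{1/2})$ to the weak formulation, uniformly in $n$. So
the initial term passes to the limit as well. Weak continuity in $L^1$
follows from the equations and from uniform integrability.

Finally, integrate the $n$th energy inequality against a nonnegative
function of time, and discard the artificial energy. The function
$(r,z)\mapsto|z|^2/(2r)+P(r)$ is convex and lower semicontinuous, and
$\bS(u):\nabla u$ is a nonnegative quadratic form. Weak lower
semicontinuity gives \eqref{eq:energy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Exhaust $\Omega$ by smooth open sets $\Omega_n$ with finitely many
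components. Put
\[
 \rho_{0,n}=\min\{\rho_0,n\}\one_{\Omega_n},\qquad
 m_{0,n}=\rho_{0,n}m_0/\rho_0,\qquad \delta_n=n^{-\beta-1},
\]
with $m_{0,n}=0$ on $\{\rho_0=0\}$. By dominated convergence, these data
converge in $L^1$, and their energies converge to $E_0$. Apply
Proposition~\ref{prop:fixed} on each component of $\Omega_n$, and then
Theorem~\ref{thm:A}.
\end{proof}

Below the threshold, we iterate the perturbation step.

\begin{proposition}[From subsolutions to solutions]\label{prop:h}
Let $d=3$ and $1\le\gamma<9/8$. Let $(\bar\rho,\bar u,\bar R)$ be a
subsolution on $[0,T]$, let $M>\sup_t\mathcal F(t)$, and let
$0<\eta<\inf\bar\rho$. Then there is a renormalized weak solution
$(\rho,u)\in C([0,T];L^{6/5}\times H^1_0)$ that agrees with
$(\bar\rho,\bar u)$ at $t=0$ and $t=T$, and satisfies
\[
 \rho\ge\bar\rho-\eta,\qquad
 \sup_t\big(\|\rho-\bar\rho\|_{6/5}+\|\nabla(u-\bar u)\|_2\big)\le\eta,
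 \qquad\mathcal E=M\ \text{ a.e.}
\]
\end{proposition}

\begin{proof}
We construct subsolutions $(\rho_k,u_k,R_k)$, $k\ge1$, with
$\sup\mathcal F_k<M$, starting from the given one.

At stage $k$, choose $0<\eta_k<\min\{2^{-k}\eta,M-\sup\mathcal F_k\}$. Add
to $R_k$ a multiple of $\Id$, depending only on time, so that
$\mathcal F_k\equiv M-\eta_k$. We keep the notation $R_k$. This field is
now uniformly positive definite. By its piecewise continuity, there are
finitely many disjoint boxes $I\times Q$ and matrices $\Gamma$, as in
Proposition~\ref{prop:step}, with
\[
 \sum|I||Q|\tr\Gamma\ge\frac12\int_{Q_T}\tr R_k .
\]
Apply that proposition to these boxes in turn, with errors of total size at
most $\eta_k/2$. By \eqref{eq:step1}, each application preserves the
hypothesis on the remaining boxes. The result is the next subsolution, and
\[
 \frac{c_*}2\int_{Q_T}\tr R_k\le\int_{Q_T}\tr(\bK_{k+1}-\bK_k)
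 \le\int_{Q_T}|\bK_{k+1}-\bK_k|\le\int_{Q_T}\tr R_k .
\]
Since $0\le\int_{Q_T}\tr\bK_k\le2MT$, the series
$\sum_k\int_{Q_T}\tr R_k$ converges. Therefore $R_k\to0$ in $L^1$, and
$\bK_k$ converges in $L^1$.

By \eqref{eq:step2}, $(\rho_k,u_k)$ converges in
$C([0,T];L^{6/5}\times H^1_0)$ to a pair $(\rho,u)$. The limit of $\bK_k$
is then $\rho u\otimes u$. Also $\rho_ku_k\to\rho u$ and
$\rho_k^\gamma\to\rho^\gamma$ in $C([0,T];L^1)$. Thus
\eqref{eq:mass}--\eqref{eq:mom} hold. The Lipschitz pairs $(\rho_k,u_k)$
satisfy \eqref{eq:ren}, and this identity passes to the limit. Finally,
$\mathcal F_k=M-\eta_k$ gives $\mathcal E=M$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
(a) Extend $\rho_0$ to a smooth positive function on $\R^3$ that is
constant at infinity. Choose $\chi\in C_c^\infty([0,1))$ with $\chi(0)=0$,
$\chi'(0)=1$ and $\|\chi\|_\infty$ small. On $[0,1]$ put
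\[
 \bar\rho=\rho_0-\chi\dv m_0>0,\qquad \bar\rho\bar u=\chi'm_0 .
\]
This pair solves \eqref{eq:mass} and joins $(\rho_0,m_0)$ to $(\rho_0,0)$.
Let $f$ be the left side of \eqref{eq:mom} minus the right side, evaluated
on this pair. We obtain a subsolution by taking
\[
 \bar R=C\,\Id-\operatorname{diag}\Big(\int_0^{x_i}f_i\,dx_i\Big)_{i=1,2,3}
\]
with $C$ large. On each interval $[k,k+1]$, $k\ge1$, we use the stationary
subsolution
\[
 \big(\rho_0,\ 0,\ (\max\rho_0^\gamma-\rho_0^\gamma)\Id\big).
\]
Apply Proposition~\ref{prop:h} on $[k,k+1]$ for $k=0,1,\dots$ in turn. Take
errors at most $2^{-k-1}\min\{1,\inf\rho_0\}$. As energy level, take $M$
minus the dissipation accumulated up to time $k$. This dissipation is
bounded independently of $k$ and $M$, so the levels are admissible when $M$
is large. The pieces agree at the integer times. Together they form the
required solution.

(b) Approximate the given data in $L^\gamma\times L^1$ by data
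$(\rho_0,m_0)$ as in (a), with $\nabla\rho_0\not\equiv0$ in $\Omega$. Fix
the solution constructed above on $[0,1]$. Choose a small $t_0>0$ with
$\mathcal E(t_0)=M$. By continuity, $(\rho(t_0),m(t_0))$ is as close as we
wish to $(\rho_0,m_0)$ in $L^{6/5}\times L^1$, and it has finite energy.
Take this pair as the new datum and $t_0$ as the new initial time. Every
continuation obtained in (a) is then a finite-energy renormalized weak
solution with equality in \eqref{eq:energy}.

For large $n$, use the error $2^{-k}/n$ on each interval $[k,k+1]$,
$k\ge1$. As $n\to\infty$, the resulting solutions converge in
$L^{6/5}\times H^1_0$, uniformly in time. Their limit equals $(\rho_0,0)$
for $t\ge1$. It violates \eqref{eq:mom}, because
$\nabla\rho_0^\gamma\not\equiv0$. In particular, infinitely many of these
solutions are distinct.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Borell} C. Borell, Convex measures on locally convex spaces,
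\emph{Ark. Mat.} 12 (1974).
\bibitem{BCK} E. Bru\`e, M. Colombo and A. Kumar, Flexibility of
two-dimensional Euler flows with integrable vorticity, preprint (2024).
\bibitem{BE} S. Bubeck and R. Eldan, The entropic barrier: a simple and
optimal universal self-concordant barrier, \emph{Proc. COLT} (2015).
\bibitem{BV} T. Buckmaster and V. Vicol, Nonuniqueness of weak solutions to
the Navier--Stokes equation, \emph{Ann. of Math.} 189 (2019).
\bibitem{CL} A. Cheskidov and X. Luo, Sharp nonuniqueness for the
Navier--Stokes equations, \emph{Invent. Math.} 229 (2022).
\bibitem{CM} R. Coifman and Y. Meyer, On commutators of singular integrals
and bilinear singular integrals, \emph{Trans. Amer. Math. Soc.} 212 (1975).
\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi, On admissibility criteria
for weak solutions of the Euler equations, \emph{Arch. Ration. Mech. Anal.}
195 (2010).
\bibitem{DL} R. DiPerna and P.-L. Lions, Ordinary differential equations,
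transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989).
\bibitem{F} E. Feireisl, Compressible Navier--Stokes equations with a
non-monotone pressure law, \emph{J. Differential Equations} 184 (2002).
\bibitem{FNP} E. Feireisl, A. Novotn\'y and H. Petzeltov\'a, On the
existence of globally defined weak solutions to the Navier--Stokes
equations, \emph{J. Math. Fluid Mech.} 3 (2001).
\bibitem{HPZ} G. Hong, H. Peng and C. Zhu, Global renormalized
finite-energy weak solutions to the three-dimensional compressible
Navier--Stokes system on tori for $\gamma>4/3$, arXiv:2611.25843.
\bibitem{Lions} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics,
Vol.~2}, Oxford University Press, 1998.
\bibitem{LZ} Y. Liu and P. Zhang, Compactness from fractional momentum
bounds and weak solutions of the compressible Navier--Stokes equations,
arXiv:2611.27830.
\bibitem{MS} S. Modena and G. Sattig, Convex integration solutions to the
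transport equation with full dimensional concentration, \emph{Ann. Inst.
H. Poincar\'e C} 37 (2020).
\bibitem{PW} P. Plotnikov and W. Weigant, Isothermal Navier--Stokes
equations and Radon transform, \emph{SIAM J. Math. Anal.} 47 (2015).
\bibitem{Serre} D. Serre, Divergence-free positive symmetric tensors and
fluid dynamics, \emph{Ann. Inst. H. Poincar\'e C} 35 (2018).
\bibitem{W} E. Wiedemann, Existence of weak solutions for the
incompressible Euler equations, \emph{Ann. Inst. H. Poincar\'e C} 28
(2011).
\bibitem{Yu} C. Yu, Endpoint compactness and finite-energy weak solutions
for the 2D isothermal compressible Navier--Stokes, arXiv:2610.12387.
\bibitem{Rest} Non-uniqueness from the rest state for the compressible
Navier--Stokes equations with classical viscosity, preprint,
arXiv:2612.10536.
\end{thebibliography}
\end{document}
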